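\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\coker}{coker}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fM}{\mathfrak{M}}
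\newcommand{\tH}{\widetilde{H}}
\newcommand{\tphi}{\widetilde{\phi}}

\title[Derived Torelli for type III degenerate K3 surfaces]{A derived Torelli theorem and spin mapping class groups for type III degenerate K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study derived equivalences of projective type III Kulikov surfaces. We show that two such surfaces are derived equivalent if and only if their limit Mukai lattices, with monodromy vector and period, are isomorphic. For a surface with $2g-2\geq 4$ triple points and index $k$, autoequivalences also act on a closed surface of genus $g$, and half-spherical twists along exceptional bundles act as Dehn twists. We determine the image of the combined action: it is the product of the group of oriented isometries preserving the monodromy vector and the period with the $k$-spin mapping class group. As a consequence, spherical twists, half-spherical twists and standard autoequivalences do not generate the autoequivalence group in general.
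\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and motivation}
By the work of Mukai and Orlov \cite{Or1}, two smooth projective K3 surfaces are derived equivalent exactly when their Mukai lattices are Hodge isometric. The isometries that come from equivalences are the orientation-preserving ones; the last step is due to Huybrechts, Macr\`i and Stellari \cite{HMS}. For maximally degenerate curves of genus one, Opper \cite{Op} described autoequivalences by mapping classes of a punctured torus.

Much less is known for degenerate K3 surfaces. Hassett and Tschinkel \cite{HT} compared degenerations of derived equivalent K3 surfaces through their monodromy. Flops \cite{BO,Br} and relative moduli spaces \cite{BM} give equivalences between singular fibers. Arai introduced half-spherical twists \cite{A1} and used them in \cite{A2} to compute the autoequivalences preserving the main component of the stability manifold, for an open part of a type III degeneration with one compact component. He proposed compact type III surfaces as the next case. He expected half-spherical twists and standard autoequivalences to generate the whole group, and to match mapping classes of the mirror \cite[Section 1.4]{A2}.

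In this paper we treat all projective type III surfaces. We classify them up to derived equivalence, and we find the lattice isometries and mapping classes induced by their autoequivalences.

\subsection{Results}
A \emph{Kulikov model} is a proper map $\fX\to\Delta$ from a smooth threefold with trivial canonical bundle to a disc, whose fibers over $s\ne0$ are K3 surfaces and whose central fiber $X$ is a reduced simple normal crossing divisor. We always assume that it has type III, so the dual complex of $X$ triangulates $S^2$. We call $X$ a \emph{Kulikov surface} and $\fX$ a \emph{smoothing} of $X$.

The monodromy singles out an isotropic vector $\delta$ in the Mukai lattice of a smooth fiber. Put $L=\delta^\perp/\delta$, an even unimodular lattice of signature $(3,19)$. The monodromy and the periods give a vector $\lambda\in L$ and a homomorphism $\psi\colon\lambda^\perp\to\bC^*$. We call $(L,\lambda,\psi)$ the \emph{Mukai triple} of $X$ (Definition \ref{def:triple}). The number of triple points is $t=\lambda^2$, and the divisibility $k$ of $\lambda$ is the \emph{index} of $X$.

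\begin{theorem}\label{thm:A}
Two projective Kulikov surfaces are derived equivalent if and only if their Mukai triples are isomorphic. More precisely, every equivalence induces an orientation-preserving isomorphism of Mukai triples, compatibly with composition, and every orientation-preserving isomorphism arises in this way.
\end{theorem}

Half-spherical twists act trivially on $L$. They are detected by the singularity category, which is the Fukaya category of a closed surface $\Sigma$ of genus $g=t/2+1$ by a theorem of Pascaleff and Sibilla \cite{PS}. For $g\geq3$, the work of Auroux and Smith \cite{AS} then gives a homomorphism $\rho\colon\Aut D^b(X)\to\Mod(\Sigma)$ to the mapping class group. Write $O^+(L,\lambda,\psi)$ for the group of orientation-preserving automorphisms of the Mukai triple.

\begin{theorem}\label{thm:B}
Let $X$ be a projective Kulikov surface of index $k$ with $t\geq4$. There is a $k$-spin structure $\phi$ on $\Sigma$ with the following properties.
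\begin{enumerate}
\item The image of $\Aut D^b(X)\to O(L)\times\Mod(\Sigma)$ is
\[
O^+(L,\lambda,\psi)\times\Mod(\Sigma)[\phi],
\]
where $\Mod(\Sigma)[\phi]$ is the stabilizer of $\phi$.
\item The subgroup generated by half-spherical twists maps onto the second factor.
\item A nonseparating curve $c\subset\Sigma$ is represented by a half-spherical object if and only if $\phi(c)=0$.
\end{enumerate}
In particular, if $k=1$, then $\Aut D^b(X)$ surjects onto $\Mod(\Sigma)$.
\end{theorem}

Thus half-spherical twists account for the whole action on $\Sigma$. The first factor shows that Arai's expectation on generators fails, even after all spherical twists are added.

\begin{corollary}\label{cor:C}
Every projective Kulikov surface has arbitrarily small deformations to projective Kulikov surfaces $X$ for which shifts, line bundles, automorphisms, spherical twists and half-spherical twists generate a subgroup of infinite index in $\Aut D^b(X)$.
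\end{corollary}

\subsection{Relation to mirror symmetry}
A Kulikov surface with $\psi=1$ is mirror to the complement of a smooth divisor $D$ in a K3 surface $M$, with $D^2=t$ and $[D]$ of divisibility $k$; see Lekili--Ueda \cite{LU} and Hacking--Keating \cite{HK}. In this picture $(L,\lambda)$ is $(H^2(M,\bZ),[D])$, the period $\psi$ is a B-field, and $\Sigma$ is $D$. Adjunction gives a $k$-spin structure on $D$. For sufficiently ample linear systems on simply connected surfaces, Banerjee and Salter \cite{BS} proved that the monodromy group is the stabilizer of this structure. Theorem \ref{thm:B} is a categorical counterpart of their result. Both rest on the generating sets of Calderon and Salter \cite{CS1,CS2}. We do not use mirror symmetry for $X$ itself.

\subsection{Future directions}
We do not determine the kernel of the homomorphism in Theorem \ref{thm:B}, and we do not address the connectedness conjecture of \cite{A2}. Stability conditions are the natural tool for studying this kernel. One would also like a version of Theorem \ref{thm:A} for type II surfaces.

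\subsection{Organization of the paper}
Section \ref{sec:prelim} collects results on flops, twists and spin structures. Section \ref{sec:setting} defines the Mukai triple and a preferred smoothing. Theorem \ref{thm:A} is proved in Section \ref{sec:torelli}. Section \ref{sec:sing} attaches curves on $\Sigma$ to sheaves. Section \ref{sec:aut} proves Theorem \ref{thm:B} and Corollary \ref{cor:C}.

\subsection{Notations and conventions}
\begin{itemize}
\item We work over $\bC$. Functors are derived, and equivalences are $\bC$-linear and exact. For a complex space, $D^b$ means bounded complexes with coherent cohomology.
\item The disc $\Delta$ has coordinate $s$ and is shrunk when necessary. We identify projective families over $\Delta$ with projective schemes over $R=\bC\{s\}$. The inclusion of a central fiber is denoted by $i$.
\item A curve on $\Sigma$ is an isotopy class of simple closed curves. We write $\iota(a,b)$ for the geometric intersection number and $\tau_a$ for the Dehn twist.
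\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Relative equivalences and flops}
Let $\fX,\fX'$ be flat projective families with Gorenstein fibers. A kernel on $\fX'\times_R\fX$ that is perfect over both factors defines an equivalence if and only if it does so on the central fibers, and it then does so on all fibers \cite[Section 2]{HLS}. We call this a \emph{relative equivalence}.

\begin{theorem}\label{thm:flops}
Let $\fX,\fY$ be smooth threefolds over $\Delta$. Assume that both are Kulikov models, or that both are projective with numerically trivial canonical class. A bimeromorphic map between them that is an isomorphism over $\Delta\setminus0$ is a composition of flops. It extends to an equivalence $D^b(\fX)\cong D^b(\fY)$ with kernel on $\fX\times_\Delta\fY$. This restricts to an equivalence of the central fibers commuting with $i_*$.
\end{theorem}

The factorization is \cite[Corollary 3.1]{SB} in the first case and \cite{Ka,Ko} in the second. Flops give equivalences by \cite{BO,Br,VdB}. That assertion can be checked after completing at the singular points of the contraction, so it does not need projectivity.

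\subsection{Half-spherical twists}
Let $\fX$ be a projective smoothing of $X$. An object $E\in D^b(X)$ is \emph{half-spherical} if $i_*E$ is spherical. The twist $T_{i_*E}$ is then a relative equivalence, equal to the identity over $\Delta\setminus0$. Its restriction $H_E$ to $X$ is the half-spherical twist \cite[Section 4]{A1}. Restricting the defining triangle of the kernel gives, for $F\in D^b(X)$, a triangle
\begin{equation}\label{eq:half}
K\to F\to H_EF,\qquad i_*K\cong\Ext^*_{\fX}(i_*E,i_*F)\otimes i_*E.
\end{equation}
Exceptional bundles on components of $X$ are half-spherical \cite[Proposition 3.15]{ST}.

\subsection{Spin mapping class groups}\label{subsec:spin}
An \emph{$r$-spin structure} on $\Sigma$ is a $\bZ/r$-valued function $\phi$ on oriented curves with two properties. It is \emph{twist-linear}: $\phi(\tau_ab)=\phi(b)+(b\cdot a)\phi(a)$. Its sum over the oriented boundary of a subsurface is the Euler characteristic of that subsurface.

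Such a function is determined by its values on curves forming a basis of $H_1(\Sigma,\bZ)$. For $g\geq5$, its stabilizer is transitive on the oriented nonseparating curves with a given value, and any two values are taken on a pair of curves meeting once. See \cite[Sections 3, 4]{Sa} and \cite[Section 2]{CS1}.

\begin{theorem}[{\cite[Theorem B]{CS2}, \cite[Theorem B]{CS1}}]\label{thm:CS}
Let $g\geq5$. Let $b_1,\dots,b_{2g}$ be curves forming a basis of $H_1(\Sigma,\bZ)$, pairwise meeting at most once, whose intersection graph is a tree containing $E_6$.
\begin{enumerate}
\item The twists $\tau_{b_j}$ generate $\Mod(\Sigma)[\tphi]$, where $\tphi$ is the $(2g-2)$-spin structure vanishing on all $b_j$.
\item Let $r\mid 2g-2$, and let $c_j$ be nonseparating curves whose values $\tphi(c_j)$ generate $r\bZ/(2g-2)\bZ$. Then $\Mod(\Sigma)[\tphi]$ and the $\tau_{c_j}$ generate $\Mod(\Sigma)[\tphi\bmod r]$.
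\end{enumerate}
\end{theorem}

Part (1) is obtained from the framed statement in \cite{CS2} by capping off a neighborhood of $\bigcup b_j$ with a disc.

\section{Setting}\label{sec:setting}
Kulikov surfaces in this section need not be projective. The components $V_v$ are indexed by the vertices of the dual complex and the double curves $D_e$ by its edges. There are $g+1$ vertices and $3g-3$ edges. Each $V_v$ is rational, and its double curves form an anticanonical cycle. After orienting the edges, the Mayer--Vietoris spectral sequence gives
\[
H^3(X,\bZ)=Q(X):=\coker\Bigl(\bigoplus_v\Pic V_v\to\bigoplus_e\bZ\Bigr),
\]
where $(\cL_v)$ maps to $\cL_v\cdot D_e-\cL_u\cdot D_e$ on an edge $e$ from $v$ to $u$.

\begin{lemma}\label{lem:Q}
The three edges of any triangle generate $Q(X)$.
\end{lemma}
\begin{proof}
Divide by these edges. The relations given by the bundles $\cO_{V_v}(D_e)$ show that if two consecutive edges at $v$ vanish, then all edges at $v$ vanish. So the edges of each adjacent triangle vanish, and we continue over the sphere.
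\end{proof}

Fix a smoothing, and let $\tH$ be the local system of Mukai lattices over $\Delta\setminus0$. The square of the logarithm of its monodromy has rank one. Let $\delta\in H^2$ be a primitive vector spanning its image over $\mathbb Q$. Then $L=\delta^\perp/\delta$ splits as $(H^0\oplus H^4)\oplus I$, with $I$ unimodular of signature $(2,18)$. Normalize the holomorphic form by $\langle\omega_s,\delta\rangle=1$, and put
\[
\Psi_s\colon L\to\bC^*,\qquad\Psi_s(x)=\exp\bigl(2\pi\sqrt{-1}\langle\omega_s,x\rangle\bigr).
\]
We use the following results of Friedman and Scattone \cite{Fr1,FS}; see also \cite{AE}.
\begin{enumerate}
\item[(K1)] There is $\lambda\in I$ such that $s^{-\langle x,\lambda\rangle}\Psi_s(x)$ is a holomorphic unit on $\Delta$ for every $x$. The monodromy is the Eichler transvection defined by $\delta$ and $\lambda$. We have $\lambda^2=t$ and $Q(X)\cong\bZ/k$, where $k$ is the divisibility of $\lambda$. The pair $(k,t)$ determines $\lambda$ up to $O(I)$.
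\item[(K2)] Put $\psi=\lim_{s\to0}\Psi_s|_{\lambda^\perp}$. Collections $(\cL_v)$ with matching degrees on double curves map onto $\lambda^\perp\cap I$. A collection glues to a line bundle on $X$ if and only if its class lies in $\ker\psi$.
\item[(K3)] Smoothings are the arcs transverse to a smooth divisor in the $20$-dimensional smoothing component of the deformation space of $X$. Coordinates on this component are given by $\Psi|_{\lambda^\perp\cap I}$ and a $k$-th root of $\Psi(x)$, where $\langle x,\lambda\rangle=k$.
\item[(K4)] Every homomorphism $\lambda^\perp\cap I\to\bC^*$ is the period of a Kulikov surface obtained from $X$ by a topologically trivial deformation.
\end{enumerate}

\begin{definition}\label{def:triple}
The \emph{Mukai triple} of $X$ is $(L,\lambda,\psi)$. We orient the positive $3$-planes of $L$ using $\delta$ and the standard orientation of the positive $4$-planes of $\tH$. A smoothing is \emph{canonical} if $\Psi_s(x)=s^{\langle x,\lambda\rangle}\Psi^0(x)$ for a constant homomorphism $\Psi^0$.
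\end{definition}

The monodromy acts trivially on $L$, so by (K3) the triple does not depend on the smoothing. The two signs of $\delta$ give oriented triples that we identify by $-1$. Again by (K3), each extension $\Psi^0$ of $\psi$ to $L$ comes from a canonical smoothing, and canonical smoothings differ only by rescaling $s$. Half-spherical twists are taken with respect to a canonical smoothing unless stated otherwise.

Split $\tH=\langle\delta,\delta^*\rangle\oplus L$ with $\delta^*$ isotropic. For a canonical smoothing,
\begin{equation}\label{eq:omega}
\omega_s=\delta^*+z-\tfrac12z^2\delta,\qquad z=\frac{\log s}{2\pi\sqrt{-1}}\lambda+z_0,
\end{equation}
where $z_0\in L_\bC$ is determined modulo $L$ by $\Psi^0$.

\begin{lemma}\label{lem:canonical}
Let $\fX$ be a canonical smoothing of $X$.
\begin{enumerate}
\item Every line bundle on $X$ extends to $\fX$. In particular, $\fX$ is projective if $X$ is.
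\item Every line bundle on a very general fiber extends to $\fX$.
\item An isomorphism $(L',\lambda',\psi')\to(L,\lambda,\psi)$ lifts to a Hodge isometry of local systems $\tH'\to\tH$ sending $\delta'$ to $\delta$, for a canonical smoothing of $X'$. The same holds for $I$ and $H^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $l\in H^2(X,\bZ)=H^2(\fX,\bZ)$ be the class of a line bundle. By (K2), $\langle\omega_s,l\rangle$ is a constant integer $m$. The class $\delta$ comes from the fundamental class of the dual complex. So $l-m\delta$ gives a section of the line bundle with fibers $H^2(\fX_s,\cO)$, and this section vanishes identically. At $s=0$ the class $l$ maps to zero and $\delta$ does not. Hence $m=0$. We conclude by the exponential sequence and $H^1(X,\cO)=0$.

(2) Such a class is orthogonal to \eqref{eq:omega} for all values of $\log s$. Since $\lambda^2\ne0$, it lies in $\delta^\perp$ and its image lies in $\ker\psi$. By (K2) and (1), it differs from the class of a line bundle on $\fX$ by a multiple of $\delta$. This multiple has type $(1,1)$, so it is zero.

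(3) Choose the smoothing of $X'$ so that the two homomorphisms $\Psi^0$ correspond. Extend the isometry by the identity on the hyperbolic planes, and compose with an Eichler transvection to match the vectors $z_0$. The result matches the periods \eqref{eq:omega} and commutes with monodromy.
\end{proof}

\begin{lemma}\label{lem:familytorelli}
Let $\fY$ be a canonical smoothing, and let $\fM\to\Delta$ be a projective family with K3 fibers over $\Delta\setminus0$. Let $f\colon H^2(\fM_s)\to H^2(\fY_s)$ be a Hodge isometry of local systems preserving the positive cones. After composition with reflections in $(-2)$-classes of line bundles on $\fY$, it is induced by a bimeromorphic map that is an isomorphism over $\Delta\setminus0$.
\end{lemma}
\begin{proof}
Let $h$ be an ample class on $\fM$. By Lemma \ref{lem:canonical}(2), after such reflections $f(h)$ is the class of a line bundle on $\fY$ that is ample on a very general fiber. Ampleness is Zariski open on $\Delta$, so it is ample over $\Delta\setminus0$. Its sections map $\fY$ bimeromorphically to a projective family. The strong Torelli theorem gives a holomorphic section over $\Delta\setminus0$ of the scheme of polarized isomorphisms. This scheme is finite and unramified over $R[1/s]$, so the section is defined over $R[1/s]$.
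\end{proof}

\section{The derived Torelli theorem}\label{sec:torelli}

\subsection{Deforming an equivalence}
The smoothing of $X'$ will be found inside the moduli space of complexes on the smoothing of $X$.

\begin{proposition}\label{prop:deform}
Let $\Phi\colon D^b(X')\to D^b(X)$ be an equivalence between projective Kulikov surfaces, and let $\fX$ be a canonical smoothing of $X$. Then $\Phi$ extends to a relative equivalence $D^b(\fX')\to D^b(\fX)$ for a projective smoothing $\fX'$ of $X'$. The smoothing and the induced isometry $\tH'\to\tH$ are unique.
\end{proposition}
\begin{proof}
The functor $\Phi$ preserves perfect complexes and has a kernel that is perfect over both factors \cite{Ba,LO}. Let $\fM$ be the algebraic space of simple, relatively perfect complexes on $\fX/R$ without negative self-extensions \cite{Li}. Skyscraper sheaves form an open subspace of the corresponding space for $X'$. Hence $x\mapsto\Phi(\cO_x)$ identifies $X'$ with an open subspace of the central fiber of $\fM$.

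We first note that $\fM$ is smooth over $R$ at every perfect complex $E$ on $X$. By Serre duality the trace $\Ext^2(E,E)\to H^2(X,\cO)$ is an isomorphism. It sends each obstruction to deforming $E$ to the obstruction for $\det E$ \cite{STV}. The latter vanishes by Lemma \ref{lem:canonical}(1) and $H^1(X,\cO)=0$. In particular, $\fM$ is smooth of relative dimension two at the smooth points of $X'$.

Now let $x\in X'$ be singular. Then $E=\Phi(\cO_x)$ is not perfect, and $\Ext^1(E,E)=T_xX'$ has dimension three. The obstruction to lifting $E$ over $R/s^2$ is the class of the triangle
\begin{equation}\label{eq:u}
E[1]\to i^*i_*E\to E\to E[2].
\end{equation}
It is nonzero, since otherwise $E$ would be a summand of the perfect complex $i^*i_*E$. So the Zariski tangent space of $\fM$ at $x$ is $\Ext^1(E,E)$. On the other hand, $x$ lies on a surface in $X'$ at whose generic point $\fM$ is smooth over $R$. The local ring of $\fM$ at $x$ therefore has dimension at least three. Thus $\fM$ is regular of dimension three and flat over $R$ along $X'$.

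Complete $\fM$ along $X'$. The perfect complexes $\Phi(\cO_{X'})$ and $\Phi(\cO_{X'}(-1))$ have formal lifts $A_0$ and $A_1$, by the second paragraph. If $\cE$ is the twisted universal family, then $\RHom(A_0,\cE)$ is a twisted line bundle. It trivializes the twist, so we may take $\cE$ untwisted and extending the kernel of $\Phi$. Then $\RHom(A_1,\cE)$ extends the ample bundle $\cO_{X'}(1)$. By Grothendieck existence, including its version for complexes \cite[Section 3.6]{Li}, the completion and $\cE$ are algebraic over $\bC[[s]]$. Artin approximation modulo $s^2$ gives a flat projective $\fX'$ and a kernel over $R$. The total space is still regular, and the kernel is a relative equivalence because its restriction is $\Phi$.

For uniqueness, any extension defines a map $\fX'\to\fM$. It is an open immersion on central fibers, hence \'etale along $X'$ by flatness. So $\fX'$ is the analytic germ of $\fM$ along $X'$. The family is determined up to a line bundle that is trivial on $X'$, hence trivial.
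\end{proof}

\subsection{Extending an isometry}
The next proof follows Orlov's argument \cite{Or1} in families.

\begin{proposition}\label{prop:extend}
Let $\fX,\fX'$ be projective canonical smoothings. Every orientation-preserving Hodge isometry of local systems $h\colon\tH'\to\tH$ is induced by a relative equivalence.
\end{proposition}
\begin{proof}
We may compose $h$ on either side with shifts, line bundles and the relative twist $T_\cO$. These also realize the reflection in $(0,l,0)$ when $l$ is the class of a line bundle and $l^2=-2$. Indeed, $T_\cO$ sends $(1,l,0)$ to $(0,l,-1)$, and the product of the reflections in $(0,l,-1)$ and $(0,l,0)$ is $\exp(\pm l)$.

Put $v=h(0,0,1)$. Using line bundles, $T_\cO$ and a shift, we make the rank of $v$ positive. By Lemma \ref{lem:canonical}(2), and since $\fX$ has a section, $-h(1,0,0)$ is the Mukai vector of a class $[W_1]-[W_2]$ with $W_j$ vector bundles on $\fX$. Fix a polarization and write $P_W(m)=\chi(W,v(m))$. The polynomial $P=P_{W_1}-P_{W_2}$ satisfies $P(0)=1$.

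Add a common summand to the $W_j$ so that $P_{W_2}$ is not proportional to $P$. Let $N>0$ be the absolute value of a nonzero $2\times2$ minor of the values of these two polynomials. Put $W=W_1\oplus W_2^{\oplus(N-1)}$, so that $P_W=P+NP_{W_2}$. A prime dividing all values of $P_W$ divides $N$, and then divides $P(0)$. Thus the values of $P_W$ are coprime.

It follows that every $W$-twisted semistable sheaf with Hilbert polynomial $P_W$ is stable, also on the reducible fiber. The relative moduli space \cite{Yo} is projective and fine. Over $s\ne0$, its part with Mukai vector $v$ is a K3 surface \cite{Yo,BaM}. Let $\fM$ be the closure of these surfaces.

By Bridgeland and Maciocia \cite[Theorem 1.2]{BM}, $\fM$ is smooth and the universal sheaf is a relative equivalence. Their proof is local on the base. It uses that extensions on $\fX$ between distinct members lie in degrees one and two, and that the non-orthogonal pairs lie in $\fM_0\times\fM_0$, which has codimension two in $\fM\times\fM$. Comparison of Serre functors shows that $K_\fM$ is numerically trivial.

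Let $h_\fM$ be the induced isometry. Then $h_\fM^{-1}h$ fixes $(0,0,1)$. After tensoring by a line bundle on $\fX'$ it also fixes $(1,0,0)$. Its restriction to $H^2$ preserves the positive cones, because $h$ and $h_\fM$ preserve orientation \cite{HMS}. Lemma \ref{lem:familytorelli}, the first paragraph and Theorem \ref{thm:flops} show that $h_\fM^{-1}h$ comes from a relative equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Extend an equivalence by Proposition \ref{prop:deform}. It induces a Hodge isometry $h\colon\tH'\to\tH$, which preserves orientation \cite{HMS}. As $h$ commutes with monodromy, one of $\pm h$ sends $\delta'$ to $\delta$. This one matches $\Psi'_s$ with $\Psi_s$. So $\fX'$ is canonical, and we obtain an orientation-preserving isomorphism of triples. Uniqueness in Proposition \ref{prop:deform} gives compatibility with composition.

Conversely, an orientation-preserving isomorphism is realized by Lemma \ref{lem:canonical}(3) and Proposition \ref{prop:extend}. Finally, every Mukai triple has an orientation-reversing automorphism, namely $-1$ on $H^0\oplus H^4$ and the identity on $I$.
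\end{proof}

\section{The singularity category}\label{sec:sing}

\subsection{The action on $\Sigma$}
Let $X$ be projective with $g\geq3$, and let $\cS$ be the idempotent completion of $D^b(X)/\Perf(X)$. For $E,F\in D^b(X)$ we have $\Hom_\cS(E,F[j])=\Ext^{j+2n}(E,F)$ for $n\gg0$ \cite{Or2}. For every $S\in\cS$, the object $S\oplus S[1]$ comes from $D^b(X)$. We write $d(E,F)$ and $\chi(E,F)$ for the sum and the difference of the dimensions of $\Hom_\cS(E,F)$ and $\Hom_\cS(E,F[1])$.

By Artin approximation, $X$ is a fiber of a function on a smooth algebraic threefold. Fix a field isomorphism of $\bC$ with the Novikov field $\Lambda$. We use the following results.
\begin{enumerate}
\item[(F1)] $\cS$ is equivalent, as a triangulated category, to the split-closed Fukaya category of the closed surface $\Sigma$ of genus $g$ \cite[Theorem 1.4]{PS}.
\item[(F2)] Call $S\in\cS$ a \emph{curve object} if $\Hom(S,S)$ and $\Hom(S,S[1])$ are one-dimensional and $\chi(S,-)\ne0$. Such an object is a nonseparating oriented simple curve $c(S)$ with a rank one local system \cite[Theorem 1.1]{AS}.
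\item[(F3)] The shift reverses orientation, $\chi$ is the algebraic intersection pairing, and $c(T_SS')=\tau_{c(S)}c(S')$. We have $d(S,S')=\iota(c(S),c(S'))$ unless $S'$ is a shift of $S$.
\end{enumerate}
The facts (F3) are standard; see \cite[Section 2]{AS}. For the last one, split the Floer complex according to pairs of lifts to the universal cover. Two lifts with different axes contribute one dimension if their endpoints are linked, and zero otherwise. Lifts with the same axis contribute only when flux and holonomy agree.

Two curve objects have the same unoriented curve exactly when they have $d=1$ with the same curve objects. So an autoequivalence of $\cS$ acts on the graph of nonseparating curves, with edges given by $\iota=1$. The automorphism group of this graph is the extended mapping class group \cite{Sc}. The resulting mapping class preserves orientation, because autoequivalences preserve the cones $T_SS'$. This is the construction of \cite[Corollary 1.2]{AS}, and it defines
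\[
\rho\colon\Aut D^b(X)\to\Mod(\Sigma).
\]

\subsection{Curves attached to components and double curves}
Let $\fY$ be a Kulikov model related by flops to the canonical smoothing of $X$. We identify $D^b(Y)$ with $D^b(X)$ by Theorem \ref{thm:flops}. In this subsection $V_v$ and $D_e$ belong to $Y$.

Near a point $p\in D_e$ other than a triple point, write $Y=\{xy=0\}\subset\bC^3$ and $V_v=\{y=0\}$, with third coordinate $z$. In high degrees, the local self-extensions of $\cO_{V_v}$ are $\bC\{z\}$ in even degree and zero in odd degree. The structure sheaf of the other component $V_u$ is locally $\cO_{V_v}[1]$ in $\cS$.

Let $C\subset V_v$ be a smooth curve transverse to the double curves and avoiding the triple points. Its high $\mathcal{E}xt$ sheaves have finite support. Therefore any line bundle on $C$ splits in $\cS$ as $\bigoplus_pP_{p,v}$, where $p$ runs over the points of $C$ on the double curves and $P_{p,v}$ is locally the cone of $z$ on $\cO_{V_v}$. The same local description gives the following.
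\begin{itemize}
\item $P_{p,v}$ is a curve object, $P_{p,u}=P_{p,v}[1]$, and $\cO_p=P_{p,v}\oplus P_{p,u}$.
\item The objects attached to distinct points are orthogonal.
\item For a line bundle $\cL$ on a component, $d(\cL,P_{p,v})$ is one if the component contains $p$, and zero otherwise.
\end{itemize}

For fixed $S$, the number $d(S,\cO_p)$ is computed by local Betti numbers, so it is constant for all but finitely many $p\in D_e$. Take one $S$ over each nonseparating curve. By (F3), $c(P_{p,v})$ is a fixed curve $c_e$ for all but countably many $p$.

Near a triple point, $\cO/(x)$ has a periodic resolution over $\cO/(xyz)$ with differentials $x$ and $yz$. If $E$ is an exceptional bundle on $V_v$, its high self-$\mathcal{E}xt$ sheaves are therefore zero in odd degree. In even degree they are the restriction of $\mathcal{E}nd\,E$ to the anticanonical cycle. This restriction has $h^0=h^1=1$, and $\chi(E,P_{p,v})$ is the rank of $E$. So $E$ is a curve object.

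Similarly, let $\cL,\cL'$ be line bundles on distinct components $V_v,V_u$. Their high $\mathcal{E}xt$ sheaves vanish in even degree and are line bundles on $V_v\cap V_u$ in odd degree. Hence there are integers $a_e$, independent of the bundles, with
\begin{equation}\label{eq:dim}
d(\cL,\cL')=\sum_{e\text{ joining }v,u}|\cL\cdot D_e-\cL'\cdot D_e-a_e|.
\end{equation}

\begin{lemma}\label{lem:curves}
\begin{enumerate}
\item For $\cL\in\Pic V_v$ we have $c(\cL)=\prod_{e\ni v}\tau_{c_e}^{\cL\cdot D_e}\,c(\cO_{V_v})$.
\item The curves $c_e$ form a pants decomposition of $\Sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $C$ be a very general member of a very ample system on $V_v$. In the triangle $\cL(-C)\to\cL\to\bigoplus_pP_{p,v}$, the map to each summand spans the morphisms from $\cL$ to it. The summands are orthogonal, so $\cL(-C)=\prod_pT_{P_{p,v}}^{-1}\cL$. The claim follows because very ample classes generate $\Pic V_v$.

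(2) The $3g-3$ curves are disjoint, so it suffices to show that they are distinct. Suppose $c_e=c_{e'}$ with $e\ne e'$. Intersecting with the curves $c(\cO_{V_v})$ shows that $e$ and $e'$ join the same vertices $v,u$. Since $Q(Y)$ is finite, there are $\cL$ on $V_v$ and $\cL'$ on $V_u$ whose degrees differ by some $N\ne0$ on $e$, by $-N$ on $e'$, and by zero on any other edge joining $v$ and $u$. By (1), $\iota(c(\cL^m),c(\cL'^m))$ is independent of $m$. By \eqref{eq:dim} it is unbounded, a contradiction.
\end{proof}

\begin{proposition}\label{prop:dehn}
If $E$ is an exceptional bundle on a component of $Y$, then $\rho(H_E)=\tau_{c(E)}^{\pm1}$.
\end{proposition}
\begin{proof}
Transport \eqref{eq:half} to $Y$. The cohomology sheaves of $K$ are sums of copies of $E$, and $H_EE=E[-2]$. Suppose that $F$ is orthogonal to $E$ in $\cS$. Then so are $H_EF$ and $K$. Since $K$ is generated by $E$, it vanishes in $\cS$. Thus $\rho(H_E)$ fixes every nonseparating curve disjoint from $c(E)$. As $g\geq3$, it equals $\tau_{c(E)}^n$ for some $n$ \cite[Chapter 3]{FM}.

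Let $F$ be a sufficiently positive line bundle on an adjacent component, so that $m=\chi(E,F)\ne0$. The long exact sequence of \eqref{eq:u} shows that $m$ is also the Euler pairing of $i_*E$ and $i_*F$. Hence $[H_EF]=[F]-m[E]$ and $\chi(F,H_EF)=m^2$. The algebraic intersection number of $c(F)$ and $\tau_{c(E)}^nc(F)$ is $\pm nm^2$. So $n=\pm1$.
\end{proof}

\subsection{An obstruction from negative K-theory}
The next invariant will bound the image of $\rho$ from above.

\begin{proposition}\label{prop:w}
There is a twist-linear function $w$ from oriented nonseparating curves to $Q(X)\cong\bZ/k$. Its values generate $Q(X)$, and $w(c(E))=0$ for every curve object $E$ coming from $D^b(X)$.
\end{proposition}
\begin{proof}
Compose the boundary map of the localization sequence with the comparison map to topological K-theory \cite{TT,Bl}:
\[
w\colon K_0(\cS)\to K_{-1}(X)\to KU^1(X)=H^3(X,\bZ).
\]
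The equality holds because $H^1(X,\bZ)=0$ and $X$ has real dimension four. The map $w$ kills the classes coming from $D^b(X)$.

We claim that $w(P_{p,v})=\pm[e]$ for $p\in D_e\subset X$. Let $U$ be a Zariski neighborhood of $p$ in which a transverse curve $C\subset V_v$ meets the singular locus only at $p$. Consider the complexes on $U$ that are perfect away from $p$, modulo perfect complexes supported at $p$. The images of $\Perf(U)$ and of the complexes supported at $p$ generate this quotient up to summands \cite{TT}. They are orthogonal, since maps between them factor through Koszul complexes. In the idempotent completion, $\cO_C$ thus splits as $\cO_{C\setminus p}\oplus P_{p,v}$.

The class of $\cO_C$ has zero boundary in $K_{-1}(U\text{ on }p)$, so the two summands have opposite boundaries. The link of $p$ consists of two $3$-spheres glued along an unknot. The curve $C$ meets the link in a circle that links this unknot once. So the boundary of $\cO_{C\setminus p}$ generates $H^3(U,U\setminus p)\cong\bZ$. This generator maps to $\pm[e]$ in $H^3(X,\bZ)$, which proves the claim.

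It remains to show that $w(S)$ depends only on the oriented curve $c(S)$. The objects over this curve form a torsor $\{S_z\}$ under $\Lambda^*$, given by flux and holonomy. Let $\{N_y\}$ be the objects over a curve meeting it once. The surgery of $S_z$ and $N_y$ is a cone and depends only on $zy$. For a suitable orientation this gives $[S_z]+[N_y]=[S_{zy}]+[N_1]$. Hence $z\mapsto w(S_z)-w(S_1)$ is a homomorphism from a divisible group to a finite group, and so it vanishes. Twist-linearity follows from (F3) and $[T_SS']=[S']-\chi(S,S')[S]$.
\end{proof}

\section{Autoequivalence group}\label{sec:aut}

\subsection{A convenient model}
Define the \emph{reachable} edges of a Kulikov surface inductively. An edge $e$ is reachable if, at one of its ends $v$, some $\cL\in\Pic V_v$ has degree $\pm1$ on $D_e$ and degree zero on all other double curves whose edges are not already reachable. Reachable edges vanish in $Q$. As in Lemma \ref{lem:Q}, if two consecutive edges at a vertex are reachable, then all edges at that vertex are. The notion is invariant under topologically trivial deformation.

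\begin{lemma}\label{lem:model}
Let $t\geq4$ and $2k^2\mid t$. There is a Kulikov surface $Y$ with invariants $(k,t)$ and the following property.
\begin{enumerate}
\item If $k=1$, all edges are reachable. The vertices can be numbered $0,\dots,g$ so that $j$ is adjacent to $j+1$ and $0$ is adjacent to $2$.
\item If $k\geq2$, there is a spanning tree of reachable edges with a leaf $a$, whose neighbor $A$ has valence at least three in the tree. Some triangle containing the edge $Aa$ has both of its edges at $A$ reachable.
\end{enumerate}
\end{lemma}
\begin{proof}
We first construct a surface of index one with $t'=t/k^2$ triple points. If $t'=2$, glue two triangles along their boundaries. Otherwise put $n=t'/2+2$, and take the boundary of the union of the tetrahedra $\{j,j+1,j+2,j+3\}$ for $0\leq j\leq n-4$. All valences are at most six. To a vertex of valence $m$ assign a del Pezzo surface of degree $m$ with an anticanonical cycle of $m$ curves of square $-1$. These can be glued to a Kulikov surface \cite{Fr1,FS}.

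For $m\leq5$, each curve of the cycle is met by a $(-1)$-curve disjoint from the others. For $m=5$ this is seen in the Petersen graph. For $m\leq4$ the pair is obtained from $\bP^2$ or $\bP^1\times\bP^1$ by blowing up points on every boundary component. So all edges at such a vertex are reachable. This covers $t'=2$, and the vertices $0,1,2$ in general. A vertex $j\geq3$ lies in the triangle $\{j-3,j-2,j\}$, so by induction all its edges are reachable. Hence $Q=0$ and the index is one. This proves (1).

For (2), make a base change of order $k$ in a smoothing. This multiplies $\lambda$ by $k$ and turns each triangle into a lattice triangle of side $k$. Any triangulation of these large triangles using all lattice points defines a toroidal resolution, which is a Kulikov model (cf.\ \cite{Fr2}). In each large triangle choose a corner, draw the segments from it to all lattice points, and complete them to such a triangulation.

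We check that every edge on a side or on a drawn segment is reachable. Where such a line passes through a new vertex, the component has a ruling for which the two collinear edges give sections and the other double curves lie in fibers. So reachability propagates along the line. The old components are blown up at nodes of their cycles. Pulling back the line bundles used above shows that all sides are reachable. The total transforms of the successive exceptional curves then show that all edges at old vertices are reachable. The drawn segments start with such edges.

Use coordinates on one large triangle in which the chosen corner is $A=(0,0)$, and put $a=(1,0)$. The reachable edges connect all vertices other than $a$ without passing through $a$, since the original graph has no bridge. Choose a spanning tree of these vertices containing the edges from $A$ to $(1,1)$ and $(0,1)$, and add the edge $Aa$.
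\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
Take $Y$ as in Lemma \ref{lem:model}. By (K1) and (K4), we may deform it so that its triple $(I,\lambda,\psi)$ is isomorphic to that of $X$. Lemma \ref{lem:canonical}(3) gives a Hodge isometry on $H^2$ between the canonical smoothings, and up to sign it preserves the positive cones. By Lemma \ref{lem:familytorelli} and Theorem \ref{thm:flops}, the smoothings are related by flops. So Section \ref{sec:sing} applies to $Y$.

Let $\cT\subset\Mod(\Sigma)$ be the image of the group generated by half-spherical twists.

\emph{Step 1: twists in $\cT$.}
By Proposition \ref{prop:dehn}, $\cT$ contains $\tau_{c(\cL)}$ for every line bundle $\cL$ on a component of $Y$. We claim that it contains $\tau_{c_e}$ for every reachable edge $e$. Let $v$ be the end used in the definition, and put $f=c(\cO_{V_v})$. By induction and Lemma \ref{lem:curves}(1), $\cT$ contains the twists about $f$ and $\tau_{c_e}^\epsilon f$ for some $\epsilon=\pm1$. Since $\iota(f,c_e)=1$, we have $\tau_f^\epsilon\tau_{c_e}^\epsilon f=c_e$. The claim follows.

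Put $a=0$ if $k=1$. The edges at $a$ generate $Q(Y)$. This is clear for $k=1$, and follows from Lemmas \ref{lem:Q} and \ref{lem:model}(2) otherwise. We can therefore choose line bundles $\cL_v$, for $v\ne a$, so that all the sums \eqref{eq:dim} between them vanish. The curves $f_v=c(\cL_v)$ are then pairwise disjoint. Moreover, $\iota(f_v,c_e)$ is one if $v\in e$ and zero otherwise.

\emph{Step 2: index one.}
The curves $c_{01},f_1,c_{12},f_2,\dots,c_{g-1,g},f_g$ form a chain, and $c_{02}$ meets only $f_2$. A neighborhood of their union has genus $g$, so its complement consists of discs. They are therefore a system of Humphries generators \cite[Chapter 4]{FM}, and $\cT=\Mod(\Sigma)$. We take $\phi=0$.

\emph{Step 3: higher index.}
Let $k\geq2$, so that $g\geq5$. Consider the $2g$ curves $f_v$ with $v\ne a$ and $c_e$ with $e$ in the spanning tree. Their intersection graph is a tree, because $a$ is a leaf. It contains $E_6$ with branch vertex $f_A$. Matching each vertex with its edge towards $a$ gives a perfect matching. So the intersection matrix is unimodular, and the curves form a basis of $H_1(\Sigma,\bZ)$. By Theorem \ref{thm:CS}(1), their twists generate a subgroup $\Mod(\Sigma)[\tphi]$ of $\cT$.

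The function $w$ of Proposition \ref{prop:w} vanishes on all $c(\cL)$. By twist-linearity and the induction in Step 1, it also vanishes on the reachable $c_e$. Hence $w$ is invariant under $\Mod(\Sigma)[\tphi]$. By the transitivity in Section \ref{subsec:spin}, $w(c)$ depends only on $\tphi(c)$. Twist-linearity for pairs meeting once shows that this dependence is additive. The values of $w$ generate $\bZ/k$, so $w$ is a unit multiple of
\[
\phi:=\tphi\bmod k.
\]

Let $r$ be the greatest common divisor of $2g-2$ and all the numbers $\tphi(c(\cL))$. We have just shown that $k\mid r$. For the converse, let $c_{e,v}$ be $c_e$ with the orientation of $P_{p,v}$. Lemma \ref{lem:curves}(1) and twist-linearity give
\[
\sum_{e\ni v}(\cL\cdot D_e)\,\tphi(c_{e,v})\equiv0\pmod r\qquad(\cL\in\Pic V_v).
\]
The two ends of $e$ give opposite orientations. So $\tphi$ defines a homomorphism $Q(Y)\to\bZ/r$. It is surjective, because its values on the boundary of a pair of pants from Lemma \ref{lem:curves}(2) add up to $-1$. Thus $r=k$. Theorem \ref{thm:CS}(2) gives $\Mod(\Sigma)[\phi]\subset\cT$.

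\emph{Step 4: conclusion.}
Let $\mathcal C$ be the set of curves of curve objects coming from $D^b(X)$. We have shown that $\phi$ vanishes on $\mathcal C$. Conversely, $\Mod(\Sigma)[\phi]$ is transitive on nonseparating curves with $\phi=0$. Each of them is therefore represented by the image of $\cO_{V_v}$ under half-spherical twists, which is a half-spherical object. This proves (3), and shows that $\mathcal C$ is the set of nonseparating curves with $\phi=0$.

Every autoequivalence preserves $\mathcal C$. This set contains a basis of $H_1(\Sigma,\bZ)$, so it determines $\phi$. The image of $\rho$ is thus contained in $\Mod(\Sigma)[\phi]$. Half-spherical twists act trivially on $L$, because they extend to the identity over $\Delta\setminus0$. This proves (2). Part (1) follows from (2) and Theorem \ref{thm:A}. \qed

\subsection{Proof of Corollary \ref{cor:C}}
Choose finitely many collections $(\cL_v)$ of ample bundles with matching degrees, whose classes span a cone with nonempty interior in $(\lambda^\perp\cap I)_{\mathbb R}$. They remain ample on the components over a small neighborhood $B$ in the period domain. Let $h$ be a primitive vector in this cone with $h^2=2n$ large. The hypersurface $\psi(h)=1$ meets $B$. Let $X$ be a very general point of the intersection. By (K2), $X$ is projective, and
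\[
K:=\ker\psi=(H^0\oplus H^4)\oplus\bZ h.
\]

An automorphism of the Mukai triple fixes $\lambda$ and acts trivially on $\lambda^\perp/K$. So it is the identity on $K^\perp$. Thus $O^+(L,\lambda,\psi)$ is the group of oriented isometries of $K$ that act trivially on its discriminant group. It acts on the upper half-plane as the Fricke group $\Gamma_0^+(n)$ \cite[Theorem 7.1]{Do}. By Theorem \ref{thm:A}, $\Aut D^b(X)$ surjects onto $\Gamma_0^+(n)$.

Shifts and automorphisms map to the identity, line bundles to parabolic elements, and spherical twists to elements of order two. Half-spherical twists map to the identity, whichever smoothing is used to define them. Indeed, \eqref{eq:u} shows that the Euler pairing of $i_*E$ and $i_*F$ vanishes for perfect $F$. By \eqref{eq:half}, $H_E$ then preserves the numerical class of every perfect complex.

The quotient of $\Gamma_0^+(n)$ by its elliptic and parabolic elements is the fundamental group of the compact modular curve $X_0^+(n)$. This curve has positive genus for all large $n$ \cite{Th}, so the quotient is infinite. \qed

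\end{document}
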